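\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,amscd}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\P{\mathbb P}\def\T{\mathbb T}
\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cH{\mathcal H}
\def\cO{\mathcal O}\def\cB{\mathcal B}\def\cU{\mathcal U}
\def\fr{\mathfrak r}\def\fI{\mathfrak i}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\la{\lambda}
\def\om{\omega}\def\La{\Lambda}\def\vph{\varphi}
\def\lra{\longrightarrow}
\def\wt{\widetilde}
\def\lr#1{\langle#1\rangle}
\def\oM{\overline{\mathcal M}}\def\ofM{\overline{\mathfrak M}}
\def\ev{\mathrm{ev}}\def\per{\mathrm{per}}\def\red{\mathrm{red}}
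\def\SL{\mathrm{SL}}\def\pt{\mathrm{pt}}
\def\Re{\mathrm{Re}\,}\def\Im{\mathrm{Im}\,}

\begin{document}

\title{On the Multiple Cover Formula\\ for Abelian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove Oberdieck's multiple cover conjecture for the reduced Gromov-Witten invariants of abelian surfaces in all genera, in all curve classes, and with arbitrary insertions. We obtain it in the stronger form conjectured by Oberdieck and Pandharipande, as an identity in the cohomology of the moduli space of stable curves. It follows from a relation between the invariants in degrees that differ by rim tori, which we establish by averaging a Thom form over translations.
\end{abstract}

\tableofcontents

\section{Introduction}

The reduced Gromov-Witten invariants of an abelian surface are virtual counts of the curves it contains. In primitive homology classes, they can all be computed by the methods of~\cite{BOPY}. In the appendix to~\cite{Ob}, Oberdieck conjectured a formula that reduces the remaining classes to the primitive ones, in analogy with a conjecture of~\cite{OP1} for $K3$ surfaces. This formula has been confirmed for special insertions \cite{Bl1,Bl2,BC2,OP2}. An obstacle in general is that the usual degeneration formulas add up the invariants over classes of different divisibilities. These classes differ by rim tori. Tehrani and Zinger~\cite{TZ} showed that invariants in such classes can sometimes be compared by deforming a deck transformation of an abelian cover to the identity. In this paper, we apply this idea on the moduli space of curves and obtain the conjecture in full.

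\subsection{Reduced GW-invariants}

Let $A$ be a complex abelian surface and $\be\in H_2(A;\Z)$ be a nonzero effective class. The moduli space $\ofM_{g,n}(A,\be)$ of stable maps from connected curves carries a \textsf{reduced virtual class} of complex dimension $g+n$; see \cite[Section~1.4]{BOPY}. If $2g-2+n>0$, there are morphisms
$$\ev\colon\ofM_{g,n}(A,\be)\lra A^n\qquad\hbox{and}\qquad
\epsilon\colon\ofM_{g,n}(A,\be)\lra\oM_{g,n}$$
recording the images of the marked points and the domain. The \textsf{reduced GW-classes} of $A$ are
$$\cC_{g,\be}^A(\ga)=\epsilon_*\big(\ev^*\ga\cap[\ofM_{g,n}(A,\be)]^{\red}\big)\in H^*(\oM_{g,n};\Q),
\qquad \ga\in H^*(A^n;\Q)=H^*(A;\Q)^{\otimes n}.$$
We identify curve classes with their Poincar\'e duals. For each positive integer $k$ dividing $\be$, choose an abelian surface $A_k$ and an isomorphism of graded algebras
\begin{equation}\label{vph_e}
\vph_k\colon H^*(A;\Q)\lra H^*(A_k;\Q)
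\end{equation}
such that $\vph_k(\pt)=\pt$ and $\be_k\equiv\vph_k(\be/k)$ is a primitive effective class. Such choices always exist; see \cite[Section~2.2]{OP2}.

\begin{thm}[Multiple Cover Formula]\label{main_thm}
Let $A$ be an abelian surface, $\be$ be a nonzero effective curve class on $A$, and $2g-2+n>0$. For every $\ga\in H^j(A^n;\Q)$,
\begin{equation}\label{main_e}
\cC_{g,\be}^A(\ga)=\sum_{k|\be}k^{2g-3+j/2}\,\cC_{g,\be_k}^{A_k}\big(\vph_k^{\otimes n}\ga\big)
\in H^*(\oM_{g,n};\Q).
\end{equation}
\end{thm}

The class $\be$ may have square zero, and the factors of $\ga$ may have odd degrees. If the total degree $j$ is odd, every GW-class in \eqref{main_e} vanishes because of the automorphism $-1$. Theorem~\ref{main_thm} is the abelian case of the cycle-valued conjecture in \cite[Section~3.2]{OP2}. It implies the original conjecture of~\cite{Ob}, which is the abelian case of \cite[Conjecture~1]{OP2} and concerns the numbers
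$$\big\langle\tau_{a_1}(\ga_1)\ldots\tau_{a_n}(\ga_n)\big\rangle^A_{g,\be}
=\int_{[\ofM_{g,n}(A,\be)]^{\red}}\prod_{i=1}^n\psi_i^{a_i}\ev_i^*\ga_i\,.$$

\begin{crl}\label{desc_crl}
For all $g,n,a_i\in\Z^{\ge0}$ and $\ga_i\in H^{j_i}(A;\Q)$,
$$\Big\langle\prod_{i=1}^n\tau_{a_i}(\ga_i)\Big\rangle^A_{g,\be}
=\sum_{k|\be}k^{2g-3+(j_1+\ldots+j_n)/2}
\Big\langle\prod_{i=1}^n\tau_{a_i}(\vph_k\ga_i)\Big\rangle^{A_k}_{g,\be_k}\,.$$
\end{crl}

Together with~\cite{BOPY}, this determines all reduced descendant invariants of abelian surfaces. It also extends the modularity result of~\cite{BOPY} to imprimitive classes.

\begin{crl}\label{mod_crl}
Let $A=E_1\times E_2$ be a product of elliptic curves and $d\in\Z^+$. For all $g$, $a_i$, and $\ga_i$ as above, the series
$$\sum_{\ell=0}^{\infty}\Big\langle\prod_{i=1}^n\tau_{a_i}(\ga_i)\Big\rangle^A_{g,d[E_1]+\ell[E_2]}q^{\ell}$$
lies in the ring of quasimodular forms for $\Gamma_0(d)$.
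\end{crl}

\subsection{Earlier results}

Curves in primitive classes through points were counted by Bryan and Leung~\cite{BL}. The multiple cover structure first appeared in~\cite{BOPY}, where it was conjectured for $\lambda_{g-2}$-integrals and verified in genus~2. Blomme \cite{Bl1,Bl2} proved Corollary~\ref{desc_crl} for point insertions by tropical methods.

The strongest unconditional result known to us is due to Blomme and Carocci~\cite{BC2}. Using the correlated invariants of~\cite{BC1}, they proved the formula for a large class of insertions that includes all stationary descendants. Oberdieck and Pandharipande~\cite{OP2} gave another proof for point insertions with one $\lambda$-class. They also showed that Corollary~\ref{desc_crl} would follow from a conjectural GW/PT correspondence for the reduced theory of $A\times\P^1$ relative to two fibers, and that the converse implication holds as well. By \cite[Section~3.3]{OP2}, Corollary~\ref{desc_crl} is equivalent to the validity of \eqref{main_e} after pairing with tautological classes.

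Theorem~\ref{main_thm} is unconditional, places no restriction on the insertions, and holds after pairing with every cohomology class on $\oM_{g,n}$. Its proof uses none of the results above.

\subsection{GW-invariants and rim tori}\label{rim_subs}

Let $\La$ be the oriented lattice with positive basis $e_1,f_1,e_2,f_2$ and $\T=\La_{\R}/\La$. Define
$$\cB=\big\{\be\in H_2(\T;\Z)={\textstyle\bigwedge^2}\La\colon~\be\neq0,~\be^2\ge0\big\}.$$
Every $\be\in\cB$ is effective for some structure of an abelian surface on the oriented torus $\T$. The GW-classes do not depend on this structure, as we recall in Lemma~\ref{mon_lmm}, and we denote them by $\cC_{g,\be}$. For $m\in\Z^{\ge0}$, let
\begin{equation}\label{be0_e}
\be_0=e_1\wedge f_1+m\,e_2\wedge f_2,\qquad \fr=e_1\wedge e_2\,.
\end{equation}
The classes $d\be_0+\tau\fr$ with $\tau\in\Z$ have the same square, but their divisibilities are $\gcd(d,\tau)$. For $a\in\R$, let $u_a\in\SL(\La_{\R})$ be the \textsf{shear} that sends $f_1$ to $f_1+ae_2$ and fixes the other three basis vectors. Thus,
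\begin{equation}\label{shear_e}
u_a(d\be_0+\tau\fr)=d\be_0+(\tau+ad)\fr\,.
\end{equation}

The torus $\T$ is the symplectic sum of two copies of $\P^1\times V$ along $\{0,\infty\}\times V$, where $V$ is the torus spanned by $e_2$ and $f_2$ and the vanishing circle is $e_1$. The class $\fr$ is a \textsf{rim torus} of this sum. By \cite[Theorem~4.9]{TZ}, the ordinary GW-invariants of such a sum with admissible insertions are $d$-periodic in $\tau$. The reason, given in \cite[Lemma~3.8]{TZ}, is that a loop of translations of $V$ lifts to a path from the identity to a deck transformation of an abelian cover. For the reduced classes and shear-invariant insertions, the same periodicity follows from \eqref{shear_e}. The next theorem computes the primitive Fourier coefficients of this periodic function.

\begin{thm}\label{rim_thm}
Let $n,d\in\Z^+$, $2g-2+n>0$, and $\zeta$ be a primitive $d$-th root of unity. If $\ga\in H^j(\T^n;\R)$ is invariant under the shears $u_a$, then
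\begin{equation}\label{rim_e}
\sum_{\tau=0}^{d-1}\zeta^{\tau}\,\cC_{g,d\be_0+\tau\fr}(\ga)=d^{2g-3+j/2}\,\cC_{g,\be_0}(\ga)
\in H^*(\oM_{g,n};\C).
\end{equation}
\end{thm}

Up to translation, a holomorphic map from a curve $C$ to $\T$ is determined by four classes $x_1,x_2,y_1,y_2$ in $H^1(C;\Z)$. The rim torus component of its degree is the cup product $x_1\cdot x_2$. We write the GW-classes as sums of pullbacks of a Thom form over these lattice points. When the complex structure on $\T$ is close to a maximal degeneration, $y_1$ and $y_2$ are dual to combinations of the vanishing cycles of a nearby nodal curve~$C_0$. The deck transformations of the cover
$$H^1(C_0;\R)^{\oplus2}\lra H^1(C_0;\R/\Z)^{\oplus2}$$
then act on $(x_1,x_2)$ and change the degree only by rim tori. As in~\cite{TZ}, they are joined to the identity by translations, and so we can average over them without changing any cohomology class. This reduces \eqref{rim_e} to the Gauss sum of Lemma~\ref{Gauss_lmm}.

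\subsection{Related ideas}

The idea just described is all that we take from~\cite{TZ}; no symplectic sum formula is used. Several other ingredients have precedents. Blomme~\cite{Bl2} compares classes of different divisibilities by means of maximal degenerations. Refinements of double ramification cycles by torsion data, and multiple cover formulas for the resulting invariants, appear in \cite{BC2,BCK}. Computing reduced invariants in a family of targets transverse to the Hodge locus goes back to~\cite{BL}; see also~\cite{KT}. Sums of Thom forms over a lattice are the basis of the Kudla-Millson theory~\cite{KM}. Torus actions that are defined only locally, with varying ranks, are in the spirit of~\cite{CG}. Monodromy is used in~\cite{ABPZ}, in a different way, to recover insertions that do not survive a degeneration.

Our argument works with differential forms, so it does not lift \eqref{main_e} to the Chow ring. We make no claim about $K3$ surfaces.

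\subsection{Outline of the paper}

Section~\ref{prelim_sec} collects the facts we need about nodal curves, the reduced class, and monodromy. In Section~\ref{model_sec}, we express the reduced GW-classes as integrals over an explicit complex manifold. Theorem~\ref{rim_thm} is proved in Section~\ref{rim_sec}. We deduce Theorem~\ref{main_thm} and its corollaries in Section~\ref{MCF_sec}.

\section{Review of preliminaries}\label{prelim_sec}

We fix $g$, $n$, and $j$ with $2g-2+n>0$ and assume that $n\ge1$ until the end of Section~\ref{pf_subs}. We also fix a class $\al\in H^{2(g+n)-j}(\oM_{g,n};\R)$ and define $N^A_{\be}\in H_j(A^n;\R)$ by
$$\lr{\ga,N^A_{\be}}=\int_{[\ofM_{g,n}(A,\be)]^{\red}}\ev^*\ga\cup\epsilon^*\al\,.$$
By Poincar\'e duality, it is enough to prove the analogues of \eqref{main_e} and \eqref{rim_e} for these numbers.

\subsection{Families of nodal curves}\label{curves_subs}

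By~\cite{KV}, there are a smooth connected projective variety $S$ and a finite flat surjective morphism $S\to\oM_{g,n}$. Denote its degree by $\delta$, the induced family of curves by $\pi\colon\cU\to S$, the fibers of $\pi$ by $C_s$, and the union of the $n$ sections by $D$. The open subset $S^*\subset S$ parametrizing the smooth fibers is dense.

Let $\cH=R^1\pi_*\Z$ and let $\wt\cH$ be the analogous sheaf with stalks $H^1(C_s,D\cap C_s;\Z)$. The sheaves
$$\cE=R^1\pi_*\cO_{\cU}\qquad\hbox{and}\qquad\wt\cE=R^1\pi_*\cO_{\cU}(-D)$$
are vector bundles of ranks $g$ and $g+n-1$. All four sheaves commute with base change. The inclusion of the constants into the holomorphic functions gives a commutative diagram with exact rows
\begin{equation}\label{per_e}
\begin{CD}
0@>>>\Z^{n-1}@>>>\wt\cH@>>>\cH@>>>0\\
@.@VVV@VV{\wt\per}V@VV{\per}V\\
0@>>>\cO_S^{\,n-1}@>>>\wt\cE@>>>\cE@>>>0\,.
\end{CD}
\end{equation}
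The inclusions in the rows are the connecting homomorphisms; we identify $\Z^n/\Z$ with $\Z^{n-1}$ by subtracting the first coordinate from the others. We extend $\per$ and $\wt\per$ linearly to complex coefficients. We fix a Hermitian metric $|\cdot|$ on $\cE$ and a smooth complex linear splitting
\begin{equation}\label{split_e}
\wt\cE\approx\cE\oplus\C^{n-1}
\end{equation}
of the bottom row. For $\eta,\eta'\in H^1(C_s;\C)$, let $\eta\cdot\eta'$ be the value of $\eta\cup\eta'$ on $[C_s]$. If $s\in S^*$, we denote by $\|\eta\|$ the $L^2$-norm of the harmonic representative of $\eta$.

Let $s_0\in S$. Put $K=H^1(C_{s_0};\Z)$ and let $W\subset K$ be the first cohomology of the dual graph of $C_{s_0}$. On a sufficiently small neighborhood $U$ of $s_0$, the elements of $K$ and of $\wt\cH_{s_0}$ extend to sections of $\cH$ and $\wt\cH$. For $s\in U$, the resulting homomorphism $K\to\cH_s$ is induced by a map $C_s\to C_{s_0}$ that collapses disjoint circles to nodes. It is therefore injective, has primitive image, and preserves cup products. If $s\in U\cap S^*$, then $W$ is spanned by the Poincar\'e duals of these circles and
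\begin{equation}\label{KW_e}
K=W^{\perp},\qquad W=K^{\perp}\subset K
\end{equation}
in the unimodular lattice $\cH_s$. We call $(U,K)$ a \textsf{chart} centered at $s_0$. The injectivity implies that the \'etal\'e space of $\cH$ is Hausdorff. It is thus a complex manifold, locally isomorphic to $S$.

\begin{lmm}\label{curves_lmm}
Let $(U,K)$ be a chart centered at $s_0$.
\begin{enumerate}
\item[(1)] There is a constant $c_0$ such that $\|\eta^{0,1}\|\le c_0|\per\,\eta|$ for all $s\in S^*$ and $\eta\in H^1(C_s;\C)$. In particular, the norm of each $\eta\in K$ is bounded on $U'\cap S^*$ for every compact $U'\subset U$.
\item[(2)] If $\eta\in W$, then $\|\eta\|\to0$ as $s\in S^*$ approaches $s_0$.
\item[(3)] The map $\per\colon K_{\C}\to\cE_{s_0}$ is surjective, and its restriction to $W_{\C}$ is injective.
\item[(4)] If $\eta$ and $\eta'$ are germs of holomorphic $K_{\C}$-valued functions at a point $(s_0,t_0)$ of $S\times\C$, then $\eta\cdot\eta'$ lies in the ideal generated by the components of $\per\,\eta$ and $\per\,\eta'$.
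\end{enumerate}
\end{lmm}

\begin{proof}
(1) Up to a universal constant, Serre duality identifies $\per\,\eta$ with the functional $\nu\mapsto\int\eta\wedge\nu$ on holomorphic one-forms. The norm of this functional with respect to the $L^2$-metric is $\|\eta^{0,1}\|$. Choose a continuous function $\chi\colon\cU\to[0,1]$ that vanishes near the nodes, but not identically on any component of a fiber. Then $\fI\int\chi\,\nu\wedge\bar\nu$ is a continuous metric on $\cE^*$ over all of $S$ and is bounded above by the $L^2$-metric. The first claim follows by duality and the compactness of $S$. The second holds because $\|\eta\|^2=2\|\eta^{0,1}\|^2$ for real $\eta$.

(2) The dual of a vanishing cycle is represented by the differential of a function that grows linearly from $0$ to $1$ across its collar. The energy of this function is the reciprocal of the modulus of the collar, and this modulus tends to infinity.

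(3) Let $\wt C$ be the normalization of $C_{s_0}$. The groups $K_{\C}$ and $\cE_{s_0}$ are extensions of $H^1(\wt C;\C)$ and $H^1(\wt C;\cO)$, respectively, by $W_{\C}$. The map $\per$ is the identity on $W_{\C}$ and is surjective on the quotients.

(4) By (3), near $s_0$ we can write $K\otimes\cO_S=F\oplus F'$, where $F$ is the kernel of $\per$ and $F'$ is mapped isomorphically onto $\cE$. Over $S^*$, the fibers of $F$ consist of classes of holomorphic forms. The cup product thus vanishes on $F$ over $S^*$, and so everywhere. It follows that $\eta\cdot\eta'$ lies in the ideal generated by the $F'$-components of $\eta$ and $\eta'$.
\end{proof}

\subsection{The reduced class}

An abelian surface $A$ contains no rational curves, so the domain of every element of $\ofM_{g,n}(A,\be)$ is a stable curve. Therefore,
$$\ofM_{g,n}(A,\be)\times_{\oM_{g,n}}S=M\times A,$$
where $M=M(A,\be)$ parametrizes the degree $\be$ maps $C_s\to A$ that send the first marked point to $0$. This scheme is finite over $S$ and hence projective. The other marked points give a morphism $\ev'\colon M\to A^{n-1}$.

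The virtual tangent bundle of the usual obstruction theory on $M\times A$ is
$$T^{\mathrm{vir}}=TS+(\cO-\cE)^{\oplus2}.$$
The reduced class is the intersection of the Behrend-Fantechi cone with the zero section, taken inside the kernel of a surjection of the ambient bundle onto $\cO$; see \cite{KL} and \cite[Section~1.4]{BOPY}. This construction commutes with the flat base change to $S$; see \cite[Section~7]{BF}. Passing to the kernel does not change the total Chern class. By Siebert's formula \cite[Theorem~4.6]{Si}, the pullback of the reduced class is thus the part of dimension $g+n$ of
$$c(T^{\mathrm{vir}})^{-1}\cap c_F(M\times A).$$
Here $c_F(X)=c(TZ)\cap s(X,Z)$, for any embedding of $X$ into a smooth $Z$, is Fulton's canonical class \cite[Example~4.2.6]{Fu}. Since $c_F(M\times A)=c_F(M)\times[A]$, this pullback equals $[M]^{\red}\times[A]$, where
\begin{equation}\label{Siebert_e}
[M]^{\red}\equiv\big\{c(\cE)^2c(TS)^{-1}\cap c_F(M)\big\}_{g+n-2}\,.
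\end{equation}
Let $p\colon A^n\to A^{n-1}$ be the map subtracting the first coordinate from the others. We conclude that
\begin{equation}\label{NM_e}
\delta\,\lr{\ga,N^A_{\be}}=\int_{[M]^{\red}}\ev'^*(p_*\ga)\cup\al\,.
\end{equation}
The pushforward $p_*$ lowers degrees by 4 and commutes with the action of $\SL(H_1(A;\R))$.

\subsection{Curve classes and monodromy}

By the elementary divisor theorem, every element of $\cB$ is $\SL(\La)$-equivalent to a class $d\be_0$ as in \eqref{be0_e}, with unique $d\in\Z^+$ and $m\in\Z^{\ge0}$. The group $\mathrm{GL}(\La_{\R})$ acts on
$$H_j(\T^n;\R)={\textstyle\bigwedge^j}\big(\La_{\R}^{\oplus n}\big).$$
We denote by $G_{\be}$ the stabilizer of $\be$ in $\SL(\La_{\R})$.

\begin{lmm}\label{mon_lmm}
For $\be\in\cB$, the class $N_{\be}\equiv N_{\be}^A$ is the same for all structures $A$ of an abelian surface on the oriented torus $\T$ for which $\be$ is effective. Furthermore, $N_{h\be}=hN_{\be}$ for all $h\in\SL(\La)$, and $N_{\be}$ is fixed by $G_{\be}$.
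\end{lmm}

\begin{proof}
If $\be^2>0$, these structures form a Siegel upper half-space, and the first claim is the deformation invariance of the reduced class. If $\be^2=0$, then $\be=d[E]$ for an elliptic subgroup $E\subset A$; the oriented lattice $H_1(E;\Z)\subset\La$ is determined by $\be$. By the rigidity lemma applied to the compositions with $A\to A/E$, the scheme $M(A,\be)$ is the scheme of based degree $d$ maps to $E$. By \eqref{Siebert_e}, $\ev'_*(\al\cap[M]^{\red})$ is then the pushforward of a class on $E^{n-1}$ that does not depend on $A$. This class can be computed on a product $E\times E'$ and so is invariant under deformations of $E$. The first claim now follows from \eqref{NM_e}.

The second claim follows from the first by transport of structure. The group $G_{\be}$ is $\mathrm{Sp}_4(\R)$ if $\be^2>0$ and is $\SL_2(\R)^2\ltimes\mathrm{Hom}(\R^2,\R^2)$ if $\be^2=0$. In both cases, it is generated by one-parameter subgroups $\exp(aX)$ with $X$ rational and nilpotent. The function $a\mapsto\exp(aX)N_{\be}$ is polynomial. It equals $N_{\be}$ for the infinitely many $a$ with $\exp(aX)\in\SL(\La)$ and is therefore constant.
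\end{proof}

The next lemma shows that the restriction on $\ga$ in Theorem~\ref{rim_thm} loses no information.

\begin{lmm}\label{detect_lmm}
Suppose $N\in H_j(\T^n;\R)$ is fixed by $G_{\be_0}$. If $\lr{\ga,N}=0$ for every shear-invariant $\ga\in H^j(\T^n;\R)$, then $N=0$.
\end{lmm}

\begin{proof}
Let $B\subset\SL(\La_{\R})$ be the Borel subgroup preserving the flag
$$\lr{e_2}\subset\lr{e_2,f_2}\subset\lr{e_2,f_2,e_1}.$$
Its unipotent radical contains the shears. Its Lie algebra $\mathfrak b$ contains $\mathrm{Hom}(\lr{e_1,f_1},\lr{e_2,f_2})$, which carries $\be_0$ onto the four-dimensional space $\lr{e_1,f_1}\wedge\lr{e_2,f_2}$. It also contains a diagonal matrix that carries $\be_0$ to $e_1\wedge f_1-m\,e_2\wedge f_2$. Thus, $\mathfrak b\be_0$ has dimension at least 5. On the other hand, $\mathfrak{sl}(\La_{\R})\be_0$ lies in the five-dimensional space $\be_0^{\perp}$. It follows that $\mathfrak b$ and the Lie algebra of $G_{\be_0}$ span $\mathfrak{sl}(\La_{\R})$, and so $BG_{\be_0}$ contains a nonempty open subset of $\SL(\La_{\R})$.

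Let $\ga\in H^j(\T^n;\R)$ be an eigenvector of $B$. It is shear-invariant, so $\lr{\ga,N}=0$. The polynomial function $h\mapsto\lr{\ga,hN}$ thus vanishes on $BG_{\be_0}$, and therefore on $\SL(\La_{\R})$. The representation $H^j(\T^n;\R)$ is a sum of irreducible representations, each generated by an eigenvector of $B$. Hence, $N=0$.
\end{proof}

\section{A finite-dimensional model}\label{model_sec}

In Section~\ref{notation_subs}, we define a complex manifold $Y$ with a holomorphic section $\Pi$ of $\cE^{\oplus2}$. Proposition~\ref{compact_prp} controls the region where $\Pi$ is bounded. Proposition~\ref{model_prp} shows that the zeros of $\Pi$ compute the reduced GW-classes in all degrees $d\be_0+\tau\fr$ at once.

\subsection{Notation}\label{notation_subs}

Fix $d\in\Z^+$, $m\in\Z^{\ge0}$, and a real number $L\ge1$. For $t\in\C$, define an orientation-preserving real linear isomorphism $\varpi_t\colon\La_{\R}\to\C^2$ by
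$$\varpi_t(e_1)=(1,0),\quad\varpi_t(f_1)=(\fI L,t),\quad\varpi_t(e_2)=(0,1),\quad\varpi_t(f_2)=(0,\fI L).$$
It makes $\T$ into a complex torus $A_t$ and satisfies
\begin{equation}\label{varpi_e}
\varpi_{t-a}\circ u_a=\varpi_t\qquad\forall\,a\in\R.
\end{equation}
If $t=-\tau/d$ with $\tau\in\Z$, then $A_t$ is isogenous to a product of elliptic curves. The class
$$d\be_0+\tau\fr=e_1\wedge(df_1+\tau e_2)+dm\,e_2\wedge f_2$$
is then a nonnegative combination of the images of the two coordinate axes and is effective.

Let $Y$ be the set of triples $(s,\xi,t)$, where $s\in S$, $t\in\C$, and
$$\xi=x_1\otimes e_1+y_1\otimes f_1+x_2\otimes e_2+y_2\otimes f_2\in\cH_s\otimes\La$$
satisfies
\begin{equation}\label{Y_e}
x_1\cdot y_1=d,\qquad x_2\cdot y_2=dm,\qquad x_1\cdot y_2=x_2\cdot y_1=y_1\cdot y_2=0.
\end{equation}
This is an open and closed subset of the product of the \'etal\'e space of $\cH\otimes\La$ with $\C$. Thus, $Y$ is a complex manifold and $Y\to S\times\C$ is a local isomorphism. It is the disjoint union of the open subsets
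$$Y_{\tau}=\big\{(s,\xi,t)\in Y\colon x_1\cdot x_2=\tau\big\},\qquad\tau\in\Z.$$
A continuous map $C_s\to\T$ with class $\xi\in H^1(C_s;\La)$ has degree $d\be_0+\tau\fr$ if and only if \eqref{Y_e} holds and $x_1\cdot x_2=\tau$.

The two components of $\varpi_t(\xi)\in H^1(C_s;\C^2)$ are
$$\om_1=x_1+\fI Ly_1\qquad\hbox{and}\qquad\om_2=x_2+ty_1+\fI Ly_2\,.$$
By \eqref{Y_e}, on $Y_{\tau}$ they satisfy
\begin{equation}\label{bilin_e}
\fI\,\om_1\cdot\bar\om_1=2Ld,\qquad\fI\,\om_2\cdot\bar\om_2=2Ldm,\qquad\om_1\cdot\om_2=\tau+dt.
\end{equation}
We call the holomorphic section
$$\Pi=(\per\,\om_1,\per\,\om_2)$$
of the pullback of $\cE^{\oplus2}$ to $Y$ the \textsf{period section}.

We will also need perturbations of $\Pi$. Let $v$ be a smooth section of $\wt\cE^{\oplus2}$ over $S$. Locally on $Y$, choose a lift $\wt\xi$ of $\xi$ to $\wt\cH\otimes\La$ and use \eqref{split_e} to write
\begin{equation}\label{pert_e}
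\wt\per\big(\varpi_t(\wt\xi)\big)+v(s)=(\Pi_v,z)\in\cE_s^{\oplus2}\oplus(\C^2)^{n-1}.
\end{equation}
The first component is the sum of $\Pi$ and the image of $v$ in $\cE^{\oplus2}$. By \eqref{per_e}, another lift changes $\varpi_t^{-1}(z)\in\La_{\R}^{n-1}$ by an element of $\La^{n-1}$. We thus obtain a smooth map
$$\ev_v\colon Y\lra\T^{n-1},\qquad \ev_v(s,\xi,t)=\big[\varpi_t^{-1}(z)\big].$$

The automorphism
$$\sigma\colon Y\lra Y,\qquad\sigma(s,\xi,t)=(s,u_d\xi,t-d),$$
replaces $x_2$ by $x_2+dy_1$ and takes $Y_{\tau}$ to $Y_{\tau+d^2}$. It generates a free proper action of $\Z$. By \eqref{varpi_e},
\begin{equation}\label{sigma_e}
\Pi_v\circ\sigma=\Pi_v\qquad\hbox{and}\qquad\ev_v\circ\sigma=u_d\circ\ev_v\,.
\end{equation}

\subsection{Some estimates}

For $R\in\R^+$, let $Y(R)\subset Y$ be the closed subset where $|\Pi|\le R$.

\begin{prp}\label{compact_prp}
Let $R\in\R^+$.
\begin{enumerate}
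\item[(1)] There is a constant $c_R$, independent of $L$, such that
$$\|\om_1\|,\|\om_2\|,|\tau+dt|\le c_RL^{1/2}\qquad\hbox{and}\qquad\|y_1\|,\|y_2\|\le c_RL^{-1/2}$$
for every $\tau\in\Z$ and every point of $Y(R)\cap Y_{\tau}$ lying over $S^*$.
\item[(2)] For each $L$, the sets $Y(R)\cap\{|\Re t|\le R'\}$ with $R'\in\R^+$ and $Y(R)\cap Y_{\tau}$ with $\tau\in\Z$ are compact.
\end{enumerate}
\end{prp}

\begin{proof}
(1) By Lemma~\ref{curves_lmm}(1), $\|\om_i^{0,1}\|\le c_0R$. Since
$$\|\om_i\|^2=\fI\,\om_i\cdot\bar\om_i+2\|\om_i^{0,1}\|^2,$$
the bounds on $\|\om_i\|$ follow from \eqref{bilin_e}. Two holomorphic forms have zero cup product, so
$$|\tau+dt|=|\om_1\cdot\om_2|\le\|\om_1^{0,1}\|\,\|\om_2\|+\|\om_1\|\,\|\om_2^{0,1}\|=O(L^{1/2}).$$
In particular, $\Im t=O(L^{1/2})$. The remaining bounds follow in turn from
$$Ly_1=\Im\om_1\qquad\hbox{and}\qquad Ly_2=\Im\om_2-(\Im t)y_1\,.$$

(2) The points over $S^*$ are dense in $Y$. By (1) with $R+1$ in place of $R$, the function $\tau+dt$ is therefore bounded on the open set $\{|\Pi|<R+1\}$. It is thus enough to consider the sets of the first kind. Furthermore, $t$ is bounded on the open set
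$$Y'=\big\{|\Pi|<R+1,~|\Re t|<R'+1\big\}.$$
Let $(U,K)$ be a chart centered at a point $s_0$. We show that, after shrinking $U$, the component $\xi$ of every point of $Y'$ over $U$ lies in a fixed finite subset of $K\otimes\La$. Since $S$ is compact, this implies the claim.

Consider first the points over $U\cap S^*$. By (1) and the bound on $t$, the norms $\|x_i\|$ and $\|y_i\|$ are bounded. By Lemma~\ref{curves_lmm}(2), we can shrink $U$ so that the products of $x_i$ and $y_i$ with the elements of a basis for $W$ are less than 1 in absolute value. These products are integers and so vanish. By \eqref{KW_e}, $x_i,y_i\in K$.

By Lemma~\ref{curves_lmm}(1), the products of $\om_i$ with the elements of a basis for $K$ are bounded. Since the cup product is nondegenerate on $K/W$, we can write $\om_i=\om_i'+\om_i''$ with $\om_i'$ in a bounded subset of $K_{\C}$ and $\om_i''\in W_{\C}$. Then $\per\,\om_i''$ is bounded. By Lemma~\ref{curves_lmm}(3), $\om_i''$ lies in a bounded subset of $W_{\C}$ if $U$ is small enough. Thus, $\om_1$ and $\om_2$ are bounded in $K_{\C}$, and $\xi$ lies in a finite subset of $K\otimes\La$.

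An arbitrary point $(s,\xi,t)$ of $Y'$ over $U$ is a limit of points of $Y'$ over $S^*$. Since $\cH_s\to\cH_{s'}$ is injective for $s'$ near $s$, its component $\xi$ lies in the same finite set.
\end{proof}

\subsection{The reduced class as an Euler class}

Let $\Theta$ be a Thom form of $\cE^{\oplus2}\to S$ supported in the unit disk bundle. We represent the pullback of $\al$ to $S$ by a closed form, also denoted by $\al$. For $\ga\in H^j(\T^n;\R)$, let $\bar\ga$ be the translation-invariant form on $\T^{n-1}$ representing $p_*\ga$. For $v$ as in \eqref{pert_e}, define a top-degree form on $Y$ by
$$\Psi_v=\Pi_v^*\Theta\wedge\ev_v^*\bar\ga\wedge\al\,.$$

\begin{prp}\label{model_prp}
For every $L\ge1$ and $\tau\in\Z$,
$$\int_{Y_{\tau}}\Psi_0=\delta\,\lr{\ga,N_{d\be_0+\tau\fr}}.$$
\end{prp}

\begin{proof}
Let $A=A_{-\tau/d}$, $M=M(A,d\be_0+\tau\fr)$, and $Z\subset Y_{\tau}$ be the zero locus of $\Pi$ as a possibly nonreduced complex space. We first identify $Z$ with $M$. By Lemma~\ref{curves_lmm}(4) and \eqref{bilin_e}, the function $\tau+dt$ lies in the ideal of $Z$. Thus, $Z$ is a subspace of the hypersurface $\{t=-\tau/d\}$.

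For any complex space $S'$ over $S$, there is an exact sequence
$$0\lra\La\stackrel{\varpi_{-\tau/d}}{\lra}\cO^{\oplus2}\lra\cO(A)\lra0$$
of sheaves on $\cU\times_SS'$, where $\cO(A)$ is the sheaf of holomorphic maps to $A$. Since $\pi_*\cO=\cO_{S'}$, pushing forward identifies the sheaf of maps to $A$ modulo translations with the kernel of
$$\per\circ\varpi_{-\tau/d}\colon\cH_{S'}\otimes\La\lra\cE_{S'}^{\oplus2}\,.$$
The sections of this kernel that satisfy \eqref{Y_e} and $x_1\cdot x_2=\tau$ are the morphisms $S'\to Z$ over $S$. They correspond to the based maps of degree $d\be_0+\tau\fr$. By GAGA, $Z=M$ as complex spaces.

We next compare the evaluation maps. Given $f\colon C_s\to A$, choose lifts of $f$ to $\C^2$ on an open cover in which each marked point lies in only one set. Their differences form a \v Cech cocycle representing a lift $\wt\xi$. By the definition of the connecting homomorphism, $\wt\per(\varpi_t(\wt\xi))$ is the image of the tuple of values of these lifts at the marked points. Thus, $\ev_0|_Z=\ev'$.

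By Proposition~\ref{compact_prp}(2), $\Pi^*\Theta$ has compact support in $Y_{\tau}$. It is Poincar\'e dual to the localized Euler class of $\Pi$. Deforming the graph of $\Pi$ to the normal cone of $M$, as in \cite[Sections~14.1,~19.2]{Fu}, shows that this class is
$$\big\{c(\cE)^2\cap s(M,Y_{\tau})\big\}_{g+n-2}\in H_*(M;\Q);$$
note that $\dim Y_{\tau}-2g=g+n-2$. Furthermore, $c(TY_{\tau})\cap s(M,Y_{\tau})=c_F(M)$. The proof of this in \cite[Example~4.2.6]{Fu} compares two embeddings through their product by an exact sequence of cones. It applies to the analytic embedding $M\subset Y_{\tau}$, because cones over the projective scheme $M$ are algebraic by GAGA. Since $TY_{\tau}=TS\oplus\cO$, the localized Euler class equals \eqref{Siebert_e}. The claim now follows from \eqref{NM_e}.
\end{proof}

\section{The rim tori relation}\label{rim_sec}

We now prove Theorem~\ref{rim_thm}. Section~\ref{weight_subs} expresses the difference between the two sides of \eqref{rim_e} as an integral of $\Psi_0$ against a weight function and shows that this function has mean zero along the lattice of each chart. Section~\ref{average_subs} deduces that the integral vanishes. Throughout, $\ga$ is shear-invariant, $\zeta$ is a primitive $d$-th root of unity, and $L\ge d$.

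\subsection{The weight function}\label{weight_subs}

For $x=(x_1,x_2)\in\cH_s^{\oplus2}$, define
\begin{equation}\label{Phi_e}
\Phi(x)=\zeta^{x_1\cdot x_2}-
\begin{cases}d^{2g},&\hbox{if}~x_1,x_2\in d\cH_s;\\0,&\hbox{otherwise}.\end{cases}
\end{equation}
This number depends only on $x$ modulo $d$. Since the maps $K\to\cH_s$ have primitive images, $\Phi$ is a locally constant function on $Y$. It is $\sigma$-invariant. By \eqref{sigma_e} and the invariance of $\bar\ga$, so are the forms $\Psi_v$. By Proposition~\ref{compact_prp}(2), these forms have compact supports in the quotient $Y/\sigma$. We can thus define
$$I(v)=\int_{Y/\sigma}\Phi\,\Psi_v\,.$$

\begin{lmm}\label{I0_lmm}
For every smooth section $v$ of $\wt\cE^{\oplus2}$,
$$\frac{I(v)}{d\,\delta}=\sum_{\tau=0}^{d-1}\zeta^{\tau}\lr{\ga,N_{d\be_0+\tau\fr}}-d^{2g-3+j/2}\lr{\ga,N_{\be_0}}.$$
\end{lmm}

\begin{proof}
The sections $rv$ with $r\in[0,1]$ determine a closed form on $[0,1]\times(Y/\sigma)$ that restricts to $\Phi\Psi_0$ and $\Phi\Psi_v$ on the two ends. It is supported in the compact set $[0,1]\times(Y(R)/\sigma)$ for some $R$. By Stokes' theorem, $I(v)=I(0)$.

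We compute $I(0)$ on the fundamental domain $Y_0\sqcup\ldots\sqcup Y_{d^2-1}$. By \eqref{shear_e} and Lemma~\ref{mon_lmm}, $\lr{\ga,N_{d\be_0+\tau\fr}}$ is $d$-periodic in $\tau$. By Proposition~\ref{model_prp}, the first term in \eqref{Phi_e} therefore contributes
$$d\,\delta\sum_{\tau=0}^{d-1}\zeta^{\tau}\lr{\ga,N_{d\be_0+\tau\fr}}.$$

If $x_1,x_2\in d\cH_s$, then $d^2$ divides $x_1\cdot x_2$. In the fundamental domain, the second term in \eqref{Phi_e} is thus supported on an open and closed subset of $Y_0$. We mark by $^{\circ}$ the objects of Section~\ref{notation_subs} associated with $(1,m,L/d)$ instead of $(d,m,L)$. Let $\mu\colon\La\to\La$ multiply $e_1$ and $e_2$ by $d$ and fix $f_1$ and $f_2$. The map
$$\iota\colon Y_0^{\circ}\lra Y_0,\qquad\iota(s,\xi,t)=(s,\mu\xi,dt),$$
is an isomorphism onto this subset. Since $\varpi_{dt}\circ\mu=d\,\varpi_t^{\circ}$,
$$\Pi\circ\iota=d\,\Pi^{\circ}\qquad\hbox{and}\qquad\ev_0\circ\iota=\mu\circ\ev_0^{\circ}\,.$$
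The pullback of $\Theta$ by multiplication by $d$ is again a Thom form supported in the unit disk bundle. Moreover, $h\equiv d^{-1/2}\mu$ lies in $G_{\be_0}$, and so
$$\mu^*p_*\ga=d^{(j-4)/2}\,p_*h^*\ga\,.$$
By Proposition~\ref{model_prp} for $Y^{\circ}$ and Lemma~\ref{mon_lmm}, the second term in \eqref{Phi_e} contributes
$$-d^{2g}d^{(j-4)/2}\delta\,\lr{\ga,hN_{\be_0}}=-d^{2g-2+j/2}\delta\,\lr{\ga,N_{\be_0}}.\qedhere$$
\end{proof}

\begin{lmm}\label{Gauss_lmm}
If $(U,K)$ is a chart, $s\in U\cap S^*$, and $x\in\cH_s^{\oplus2}$, then
$$\sum_{\la\in(K/dK)^{\oplus2}}\Phi(x+\la)=0.$$
\end{lmm}

\begin{proof}
We work in $\cH_s/d\cH_s$ and denote by $\bar K$ and $\bar W$ the images of $K$ and $W$. The lattice $\cH_s$ is unimodular, and $K$ and $W$ are primitive. By \eqref{KW_e}, $\bar K=K/dK$ and $\bar W$ are thus the annihilators of each other, $\bar W\subset\bar K$, and $|\bar K||\bar W|=d^{2g}$. Summing over $\la_2$ first, we find that
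$$\sum_{\la_1,\la_2\in\bar K}\zeta^{(x_1+\la_1)\cdot(x_2+\la_2)}
=|\bar K|\sum_{\eta\in\bar W\cap(x_1+\bar K)}\zeta^{\eta\cdot x_2}\,.$$
The last sum is empty unless $x_1\in\bar K$. If $x_1\in\bar K$, it runs over all of $\bar W$; it then equals $|\bar W|$ if $x_2\in\bar K$ and vanishes otherwise. The first term in \eqref{Phi_e} thus sums to $d^{2g}$ if $x_1,x_2\in\bar K$ and to $0$ otherwise. The equation $x+\la=0$ has one solution in the former case and none in the latter. The two terms in \eqref{Phi_e} therefore cancel.
\end{proof}

The constant $d^{2g}$ in this computation does not depend on the rank of $K$. This is what allows a single weight function to work near all strata of $\oM_{g,n}$.

\subsection{Averaging over translations}\label{average_subs}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{rim_thm}}}]
Choose finitely many charts $(U_a,K_a)$, open sets $V_a\subset U_a$ that cover $S$, and smooth functions $\rho_a\colon S\to[0,1]$ with compact supports in $U_a$ such that $\rho_a=1$ on $V_a$. For each $a$, choose a basis for $K_a$ and lifts of its elements to sections of $\wt\cH$ over $U_a$. These determine a linear lift $c\mapsto\wt c$ on $K_{a,\R}^{\oplus2}$. Let $Q_a\subset K_{a,\R}^{\oplus2}$ be the cube of vectors with all coordinates in $[0,d]$; it is a fundamental domain for $dK_a^{\oplus2}$. For $c=(c_a)$ in $Q\equiv\prod_aQ_a$, define
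$$v(c)=\sum_a\rho_a\,\wt\per(\wt c_a).$$
This is a smooth section of $\wt\cE^{\oplus2}$ over $S$.

These sections are uniformly bounded and do not depend on $L$. Thus, there is a number $R$, independent of $L$, such that all forms $\Psi_{v(c)}$ are supported in $Y(R)$. By Lemma~\ref{curves_lmm}(1), the basis elements of $K_a$ have bounded norms over $V_a\cap S^*$. By Proposition~\ref{compact_prp}(1), their products with $y_1$ and $y_2$ are $O(L^{-1/2})$ on $Y(R)$. These products are integers. We can therefore fix $L\ge d$ so large that
\begin{equation}\label{perp_e}
y_1,y_2\in K_a^{\perp}\qquad\hbox{whenever}\quad(s,\xi,t)\in Y(R),~~s\in V_a\cap S^*.
\end{equation}

By Lemma~\ref{I0_lmm}, it is enough to show that the integral of $I(v(c))$ over $Q$ is zero. We now use the fundamental domain $\{0\le\Re t<d\}$ for $\sigma$ and sum over the sheets of the local isomorphism $Y\to S\times\C$. This gives
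\begin{equation}\label{unfold_e}
\int_QI(v(c))\,\mathrm dc=\int_{S^*\times\{0\le\Re t<d\}}
\bigg(\sum_{\xi}\Phi(x)\int_Q\Psi_{v(c)}\big|_{(s,\xi,t)}\,\mathrm dc\bigg),
\end{equation}
where $\xi=(x,y)$ runs over the solutions of \eqref{Y_e} in $\cH_s\otimes\La$. By Proposition~\ref{compact_prp}(2), the forms are supported in a fixed compact subset of the closure of this domain. This justifies the changes in the order of summation and integration. We show that the expression in parentheses vanishes at every point $(s,t)$.

Choose $a$ so that $s\in V_a$. Fix $y=(y_1,y_2)$ and the parameters $c_b$ with $b\neq a$. By \eqref{perp_e}, we can assume that $y_1,y_2\in K_a^{\perp}$. The set of solutions $x$ of \eqref{Y_e} is then a union of cosets of $K_a^{\oplus2}$. Let $x+K_a^{\oplus2}$ be one of them.

Choose lifts $\wt x$ and $\wt y$ near $s$. On the sheet of $Y$ indexed by $(x+\la,y)$, with $\la\in K_a^{\oplus2}$, we use the lift $(\wt x+\wt\la,\wt y)$. Since $\rho_a=1$ near $s$, the left-hand side of \eqref{pert_e} on this sheet is
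$$\wt\per\big(\varpi_t(\wt x,\wt y)\big)+\wt\per\big(\wt\la+\wt c_a\big)+\sum_{b\neq a}\rho_b\,\wt\per(\wt c_b)$$
on a neighborhood of $(s,t)$. It depends on $\la$ and $c_a$ only through their sum. The value of $\Psi_{v(c)}$ at $(s,t)$ on this sheet is therefore $\psi(\la+c_a)$ for a continuous function
$$\psi\colon K_{a,\R}^{\oplus2}\lra{\textstyle\bigwedge^{\mathrm{top}}}\,T^*_{(s,t)}(S\times\C).$$
This function has compact support, because $Y(R)$ has only finitely many points over $(s,t)$. The translates of $Q_a$ by $dK_a^{\oplus2}$ tile $K_{a,\R}^{\oplus2}$, and $\Phi$ is invariant under these translations. Thus,
$$\sum_{\la\in K_a^{\oplus2}}\Phi(x+\la)\int_{Q_a}\psi(\la+c_a)\,\mathrm dc_a
=\bigg(\sum_{\la\in(K_a/dK_a)^{\oplus2}}\Phi(x+\la)\bigg)\int_{K_{a,\R}^{\oplus2}}\psi\,.$$
This vanishes by Lemma~\ref{Gauss_lmm}. Summing over the cosets and over $y$ and integrating over the remaining parameters $c_b$, we conclude that \eqref{unfold_e} is zero.
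\end{proof}

\begin{eg}
By \cite[Theorem~1]{BOPY}, the number of genus 2 curves of type $(d_1,d_2)$ up to translation is
$$\nu(d_1,d_2)=\sum_{k|\gcd(d_1,d_2)}k^3\sum_{r|(d_1d_2/k^2)}r\,.$$
Take $g=2$, $n=1$, $\ga=\pt$, $m>0$, and $d$ prime. The classes $d\be_0+\tau\fr$ with $0<\tau<d$ are of type $(1,d^2m)$, and the corresponding numbers $\zeta^{\tau}$ add up to $-1$. Thus, \eqref{rim_e} becomes
$$\nu(d,dm)-\nu(1,d^2m)=d^3\nu(1,m),$$
in agreement with the formula above.
\end{eg}

\section{The multiple cover formula}\label{MCF_sec}

The only class of divisibility $d$ on the left-hand side of \eqref{rim_e} is $d\be_0$. Along with Lemma~\ref{detect_lmm}, this relation thus determines all GW-classes from the primitive ones. It remains to check that the right-hand side of \eqref{main_e} satisfies the same relation.

\subsection{Proof of Theorem~\ref{main_thm}}\label{pf_subs}

Let $w=2g-3+j/2$. For $\be\in\cB$, choose $h\in\SL(\La_{\R})$ so that $h\be$ is a primitive element of $\cB$. If $\be=d\be_0$, for example, we can divide $f_1$ by $d$ and multiply $f_2$ by $d$. Define
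$$P_{\be}=h^{-1}N_{h\be}\in H_j(\T^n;\R).$$
Primitive elements of $\cB$ with the same square are $\SL(\La)$-equivalent. By Lemma~\ref{mon_lmm}, $P_{\be}$ is therefore independent of $h$. It follows that
\begin{equation}\label{Peq_e}
P_{h\be}=hP_{\be}\qquad\hbox{whenever}\quad h\in\SL(\La_{\R}),~~\be,h\be\in\cB.
\end{equation}

Identify $A$ and $A_k$ with $\T$ as oriented tori. The cohomology of $\T$ is an exterior algebra, and $\vph_k$ preserves the point class. Thus, the isomorphism \eqref{vph_e} is $(h_k^{-1})^*$ for some $h_k\in\SL(\La_{\Q})$, and $\be_k=h_k(\be/k)$. It follows that $\lr{\vph_k^{\otimes n}\ga,N_{\be_k}}=\lr{\ga,P_{\be/k}}$. We therefore need to show that
$$N_{\be}=N_{\be}'\equiv\sum_{k|\be}k^wP_{\be/k}\qquad\forall\,\be\in\cB.$$

We proceed by induction on the divisibility $d$ of $\be$. The case $d=1$ holds by definition. Suppose $d>1$. Both sides are $\SL(\La)$-equivariant, so we can assume that $\be=d\be_0$. Let $\ga$ be shear-invariant. If $k$ divides $d$ and $\tau$, then
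$$\lr{\ga,P_{(d\be_0+\tau\fr)/k}}=\lr{\ga,u_{\tau/d}P_{d\be_0/k}}=\lr{\ga,P_{d\be_0/k}}$$
by \eqref{shear_e} and \eqref{Peq_e}. Thus,
\begin{equation}\label{Nprime_e}
\sum_{\tau=0}^{d-1}\zeta^{\tau}\lr{\ga,N'_{d\be_0+\tau\fr}}
=\sum_{k|d}k^w\lr{\ga,P_{d\be_0/k}}\sum_{r=0}^{d/k-1}\zeta^{kr}
=d^w\lr{\ga,N_{\be_0}},
\end{equation}
since the inner sum vanishes unless $k=d$.

By Theorem~\ref{rim_thm}, the two ends of \eqref{Nprime_e} are also equal when $N'$ is replaced by $N$. For $0<\tau<d$, the class $d\be_0+\tau\fr$ has divisibility less than $d$, and so the corresponding terms for $N$ and $N'$ agree by induction. Hence,
$$\lr{\ga,N_{d\be_0}-N'_{d\be_0}}=0$$
for every shear-invariant $\ga$. By Lemma~\ref{mon_lmm} and \eqref{Peq_e}, this difference is fixed by $G_{\be_0}$. By Lemma~\ref{detect_lmm}, it vanishes. This establishes \eqref{main_e} for $n\ge1$.

Suppose $n=0$, so that $g\ge2$. Let $\theta\in H^2(A;\Q)$ be an ample class. By \eqref{NM_e} with one marked point, $\cC^A_{g,\be}(\theta)=0$, because $p_*\theta=0$. By the divisor equation, the pushforward of this class to $\oM_g$ is the product of $\lr{\theta,\be}\neq0$ and the unmarked GW-class. Thus, every term in \eqref{main_e} vanishes in this case.\qed

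\subsection{Proofs of the corollaries}

\begin{proof}[{\bf\emph{Proof of Corollary~\ref{desc_crl}}}]
If $2g-2+n>0$, the domains of all stable maps are stable curves. The classes $\psi_i$ are then pulled back from $\oM_{g,n}$, and the claim follows by pairing \eqref{main_e} with $\psi_1^{a_1}\ldots\psi_n^{a_n}$. If $g=0$, the moduli spaces are empty. If $(g,n)=(1,0)$, both sides vanish for dimensional reasons.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Corollary~\ref{mod_crl}}}]
We follow the corresponding deduction for $K3$ surfaces in~\cite{BB}. For $r\in\Z^+$, let $\phi_r$ be the automorphism of $H^*(A;\Q)$ induced by dividing $f_1$ by $r$ and multiplying $f_2$ by $r$. It preserves the point class and sends $r[E_1]+\ell[E_2]$ to $[E_1]+r\ell[E_2]$ for every $\ell$. By \cite[Theorem~3]{BOPY}, the series
$$\sum_{\ell=0}^{\infty}b_r(\ell)q^{\ell},\qquad\hbox{where}\quad
b_r(\ell)=\Big\langle\prod_{i=1}^n\tau_{a_i}(\phi_r\ga_i)\Big\rangle^A_{g,[E_1]+\ell[E_2]},$$
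lies in the ring of quasimodular forms for $\SL_2(\Z)$. By Corollary~\ref{desc_crl}, the series in question equals
$$\sum_{kr=d}k^{2g-3+(j_1+\ldots+j_n)/2}\sum_{\ell=0}^{\infty}b_r(r\ell)q^{k\ell}.$$
The operator $\sum b(\ell)q^{\ell}\mapsto\sum b(r\ell)q^{\ell}$ takes quasimodular forms for $\SL_2(\Z)$ to quasimodular forms for $\Gamma_0(r)$. The substitution $q\mapsto q^k$ takes the latter to quasimodular forms for $\Gamma_0(kr)$.
\end{proof}

\end{document}
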